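\documentclass[11pt,oneside]{amsart}
\usepackage[centering]{geometry}
\usepackage{amssymb,bm}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cP{\mathcal{P}}
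\newcommand\cT{\mathcal{T}}
\newcommand\cY{\mathcal{Y}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fd{\mathfrak{d}}
\newcommand\fl{\mathfrak{l}}
\newcommand\fo{\mathfrak{o}}
\newcommand\fy{\mathfrak{y}}
\newcommand\fz{\mathfrak{z}}
\newcommand\bv{\mathbf{v}}
\newcommand\bw{\mathbf{w}}
\newcommand\bs{\backslash}
\newcommand\eps{\varepsilon}
\newcommand\ov{\overline}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}

\title[The sup-norm problem for $\GL(n)$ and arbitrary $K$-types]{The non-spherical sup-norm problem for $\GL(n)$: beyond the local bound for every $K$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal representation of $\GL(n,\ZZ)\bs\GL(n,\RR)$ with spectral density $\Delta(\pi)$ and minimal $K$-type $\tau_\pi$. Blomer, Harcos, Maga and Mili\'cevi\'c bounded the associated vector-valued form on compact sets by $(\Delta(\pi)\dim\tau_\pi)^{1/2-\delta}$. We prove the bound $\Delta(\pi)^{1/2-\delta}$, for all $n$ and all $\pi$. We also remove the minimality assumption, and save a power over the local bound for every $K$-type. The main tool is a quantitative non-concentration theorem for arbitrary vectors in a cuspidal representation.
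\end{abstract}

\maketitle

\section{Introduction}
A cusp form of large $K$-type has many components, and one would like to know how large they can be together at a single point. We show that on $\GL(n)$ their number does not enter the local bound, and that Hecke operators improve this local bound by a power, whatever the representation and the $K$-type.

\subsection{The sup-norm problem}
On a compact part of a locally symmetric space, an $L^2$-normalized joint eigenfunction is bounded by the square root of the spectral density \cite{Sa}. For Hecke eigenfunctions one hopes to save a power. Iwaniec and Sarnak \cite{IS} did so for $\GL(2)$, Blomer and Maga \cite{BM} for $\GL(n)$ (see \cite{Gi} for an explicit exponent), and Marshall \cite{Ma} for most quasi-split groups. Nontrivial $K$-types were considered on compact quotients by Ramacher and Wakatsuki \cite{RW}. Blomer, Harcos, Maga and Mili\'cevi\'c studied vector-valued forms of large minimal $K$-type, first on $\SL_2(\CC)$ \cite{BHMM1} and then on $\GL(n)$ \cite{BHMM}. The latter paper is our point of departure.

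\subsection{Cusp forms and their archimedean data}\label{data}
Let $n\geq2$, and put
\[G:=\SL_n^\pm(\RR),\qquad\Gamma:=\GL_n(\ZZ),\qquad K:=\mathrm{O}(n),\qquad N:=n(n-1)/2.\]
Let $(\pi,V_\pi)$ be a cuspidal automorphic representation in $L^2(\Gamma\bs G)$, so that $V_\pi$ is irreducible and the Hecke operators act on it by scalars. For a $K$-type $\tau$ of $\pi$, let $\Phi_\tau=(\phi_j)$ be an orthonormal basis of the whole isotypic subspace $V_\pi(\tau)$. For a compact set $\Omega\subseteq G$, we wish to bound
\[\|\Phi_\tau|_\Omega\|_\infty:=\sup_{x\in\Omega}\|\Phi_\tau(x)\|,\qquad\text{where}\qquad\|\Phi_\tau(x)\|^2:=\sum_j|\phi_j(x)|^2.\]

We recall some facts from \cite[\S1.2, \S3, \S6.2]{BHMM}. The representation $\pi$ is induced from $r$ discrete series representations of weights $\ell_1\geq\dotsb\geq\ell_r\geq2$ and $s=n-2r$ characters, with a continuous parameter $\mu'\in\CC^{r+s}$ satisfying $|\Re\mu'_j|<1/2$. Its infinitesimal character $\Lambda\in\CC^n$ has the entries $\mu'_j\pm(\ell_j-1)/2$ for $j\leq r$ and $\mu'_j$ for $j>r$. The minimal $K$-type $\tau_\pi$ occurs once. Its highest weight consists of $\ell_1,\dotsc,\ell_r$ followed by ones and zeros, and it is dominated by the highest weight of every $K$-type of $\pi$. We put
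\[\Delta(\pi):=\prod_{i<j}(1+|\Lambda_i-\Lambda_j|).\]
Up to bounded factors, this is the Plancherel volume denoted by the same symbol in \cite{BHMM}; see \S7.3 there.

Let $(X_i)$ be a basis of $\fg:=\mathfrak{sl}_n(\RR)$, orthonormal for the Frobenius norm, and put
\[\cL:=1-\sum_iX_i^2.\]
Then $\cL$ acts on $V_\pi(\tau)$ by a scalar $T^2$ with $T=T(\pi,\tau)\geq1$. If $\bm\lambda$ is the highest weight of $\tau$, then (see \S\ref{laplace})
\begin{equation}\label{Tsize}
T\asymp1+\|\Lambda\|+\|\bm\lambda\|.
\end{equation}

\subsection{Sup-norm bounds}
The main theorem of \cite{BHMM} states that
\begin{equation}\label{old}
\|\Phi_{\tau_\pi}|_\Omega\|_\infty\ll_\Omega(\Delta(\pi)\cdot\dim\tau_\pi)^{1/2-\delta}
\end{equation}
for a very small $\delta=\delta(n)>0$. Our first result removes the dimension from this bound and still saves a power.

\begin{theorem}\label{thm1}
There is a $\delta=\delta(n)>0$ such that, for every cuspidal $\pi$ and every compact set $\Omega\subseteq G$,
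\[\|\Phi_{\tau_\pi}|_\Omega\|_\infty\ll_\Omega\Delta(\pi)^{1/2-\delta}.\]
\end{theorem}

No regularity or temperedness is assumed. The discarded factor $(\dim\tau_\pi)^{1/2}$ can be as large as $T^{\lfloor(n-1)^2/4\rfloor/2}$. In the weight aspect, the gain takes the following numerical form.

\begin{corollary}\label{cor}
Let $n\geq3$, and let $\mu'$ lie in a bounded set $I$. Then \eqref{old} holds, with an implied constant depending also on $I$, for
\[\delta=\frac{n-2}{6n-4}\geq\frac1{14}.\]
If $n=3$ and $r=s=1$, then $\|\Phi_{\tau_\pi}|_\Omega\|_\infty\ll_{\Omega,I}\ell_1^{3/2-\delta'}$ with an absolute constant $\delta'>0$.
\end{corollary}

The last case contains the symmetric squares of holomorphic cusp forms. The exponent obtained for it in \cite[Th.~2]{BHMM} is $27/14+\eps$.

Our second result allows any $K$-type.

\begin{theorem}\label{thm2}
There is a $\delta=\delta(n)>0$ such that, for every cuspidal $\pi$, every $K$-type $\tau$ of $\pi$ with highest weight $\bm\lambda$, and every compact set $\Omega\subseteq G$,
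\[\|\Phi_\tau|_\Omega\|_\infty\ll_\Omega(1+\|\Lambda\|+\|\bm\lambda\|)^{n(n-1)/4-\delta}.\]
\end{theorem}

Both theorems are cases of one statement. Fix a bi-$K$-invariant compact neighborhood $\Omega_0$ of the identity, sufficiently large in terms of $n$, and define a truncated formal degree by
\[\fd(\pi,\tau)^{-1}:=\min_{\substack{v\in V_\pi(\tau)\\\|v\|=1}}\int_{\Omega_0}|\langle\pi(g)v,v\rangle|^2\,dg.\]
We call $\fd(\pi,\tau)^{1/2}$ the \emph{local bound}. It bounds $\|\Phi_\tau|_\Omega\|_\infty$ up to a constant without any arithmetic (Remark~\ref{localremark}). On the other hand, no smaller quantity bounds $|c(1)|/\|c\|_{L^2(\Omega_0)}$ for all matrix coefficients $c$ of vectors in $V_\pi(\tau)$.

\begin{theorem}\label{thm3}
There is a $\delta=\delta(n)>0$ such that, for $\pi$, $\tau$, $\Omega$ as in Theorem~\ref{thm2},
\[\|\Phi_\tau|_\Omega\|_\infty\ll_\Omega\fd(\pi,\tau)^{1/2}\,T(\pi,\tau)^{-\delta}.\]
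\end{theorem}

\begin{remark}
The exponents $\delta$ in Theorems~\ref{thm1}--\ref{thm3} are very small, and we have not computed them. The mean square of $\|\Phi_\tau(x)\|$ over $\Gamma\bs G$ is $\dim V_\pi(\tau)$, so the natural ultimate goal is the bound $(\dim V_\pi(\tau))^{1/2}T^\eps$. We do not reach it for any $n$. Note, however, that for spherical $\pi$ the $O(T^{\lfloor n/2\rfloor})$ isotypic subspaces with $\|\bm\lambda\|\leq T$ have total dimension $\asymp T^N$. Hence, barring escape of mass, the exponent in Theorem~\ref{thm2} is within $n/4$ of the best possible one.
\end{remark}

\subsection{Non-concentration of cusp forms}
Let $\rho$ be the left regular representation of $G$ on $L^2(G)$, that is, $\rho(g)u(h):=u(g^{-1}h)$. Theorem~\ref{thm3} rests on the following result, according to which a cusp form correlates poorly with every quasimode of $\rho(\cL)$.

\begin{theorem}\label{thm4}
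There is a $\delta=\delta(n)>0$ with the following property. Let $\phi$ be any unit vector in any cuspidal $V_\pi$, and let $T\geq1$ be arbitrary. If $\Omega\subseteq G$ is compact, $x\in\Omega$, and $u\in C^\infty(G)$ is supported in $\Omega$, then
\[\int_G\phi(xg)\ov{u(g)}\,dg\ll_\Omega T^{-\delta}\bigl(\|u\|+T^{-1}\|\rho(\cL)u-T^2u\|\bigr).\]
\end{theorem}

The frequencies of a quasimode lie near an ellipsoid in $\fg$. Given a subvariety of this ellipsoid, a rational matrix either nearly preserves it or moves it to a transverse position, and the second case is handled by induction on the dimension. This is a quantitative form of the parallel/transverse argument of Shem-Tov and Silberman \cite{SS1,SS2}. The matrices of the first kind satisfy an exact algebraic condition, as in the Diophantine lemmata of \cite{BL,SV,BM,Ma}.

The difficulty is that these matrices may fill out a subgroup as large as $\GL_{n-1}$, whereas the amplifiers of \cite{Ma,SS2} need a small subgroup. (A large subgroup is treated in \cite{FS} for certain non-tempered lifts.) We overcome this with two devices. We apply the Hecke relation at generic \emph{neighbors} of the standard lattice, which removes all off-diagonal returns along the subgroup. We then bound the diagonal terms spectrally, after annihilating the non-generic spectrum by a single Hecke operator at the prime $2$, in the spirit of Lindenstrauss and Venkatesh \cite{LV}.

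\subsection{Plan of the paper and notations}
Section~\ref{sec2} estimates $\fd(\pi,\tau)$ and deduces all other results from Theorem~\ref{thm4}. Section~\ref{sec3} sets up a microlocal calculus, Section~\ref{sec4} contains the amplification, and Section~\ref{sec5} the Diophantine analysis. Theorem~\ref{thm4} is proved in Section~\ref{sec6}.

Implied constants, and the meaning of ``large'' and ``small'', may depend on $n$ and on the compact sets involved. All exponents depend only on $n$. The Haar measure on $G$ gives $\Gamma\bs G$ volume one. We identify $G$ with $\GL_n(\RR)/\RR_{>0}$, and we write $d:=\dim\fg=n^2-1$.

\section{Bounds for matrix coefficients}\label{sec2}
In this section we make the local bound explicit, and we reduce Theorems~\ref{thm1}--\ref{thm3} and Corollary~\ref{cor} to Theorem~\ref{thm4}.

\subsection{The Laplace eigenvalue}\label{laplace}
We may take each $X_i$ symmetric or skew-symmetric. Put $\cC_K:=-\sum_{\text{skew}}X_i^2$, and let $\cC:=\sum_{\text{sym}}X_i^2+\cC_K$ be the Casimir element. Then $\cL=1-\cC+2\cC_K$. Here $\cC_K$ acts on $\tau$ by a scalar $c_\tau\asymp\|\bm\lambda\|^2$, and $\cC$ acts on $V_\pi$ by the scalar $\|\Re\Lambda\|^2-\|\Im\Lambda\|^2+O(1)$. Thus
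\begin{equation}\label{Tformula}
T^2=\|\Im\Lambda\|^2-\|\Re\Lambda\|^2+2c_\tau+O(1),
\end{equation}
which gives the upper bound for $T$ in \eqref{Tsize}. Since each $-X_i^2$ is a positive operator, we have $c_\tau\leq T^2$. By \S\ref{data} we get $\|\Re\Lambda\|\ll1+\|\bm\lambda\|\ll T$, and then \eqref{Tformula} gives $\|\Im\Lambda\|\ll T$. This proves \eqref{Tsize}. In particular,
\begin{equation}\label{DeltaT}
\Delta(\pi)\ll T^N.
\end{equation}

\subsection{The truncated formal degree}
The first lemma is a variant of the relative trace argument of Bernstein and Reznikov \cite{BR}.

\begin{lemma}\label{degree1}
For every $K$-type $\tau$ of $\pi$ we have $\fd(\pi,\tau)\ll T^N$.
\end{lemma}

\begin{proof}
Let $v\in V_\pi(\tau)$ be a unit vector, and fix a compact neighborhood $\omega$ of the identity with $\omega^{-1}\omega\subseteq\Omega_0$. For $g\in\omega$ we have
\[\langle\pi(\cC_K)\pi(g)v,\pi(g)v\rangle=\sum_{\text{skew}}\|\pi(\Ad(g^{-1})X_i)v\|^2\leq CT^2\]
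with $C=C(n)$. Let $P$ be the projection of $V_\pi$ onto the sum of the spaces $V_\pi(\tau')$ with $c_{\tau'}\leq2CT^2$. By Chebyshev's inequality, $\|P\pi(g)v\|^2\geq1/2$. The subrepresentation theorem and Frobenius reciprocity give $\dim V_\pi(\tau')\leq(\dim\tau')^2$. Hence $\rk P\ll T^N$ by the Peter--Weyl theorem and Weyl's law on the $N$-dimensional manifold $K$.

Now consider the positive operator $A:=\int_\omega\langle\cdot,\pi(g)v\rangle\pi(g)v\,dg$. We have $\tr(AP)\geq\vol(\omega)/2$, so the Cauchy--Schwarz inequality yields
\[T^{-N}\ll\tr(A^2)=\int_\omega\int_\omega|\langle\pi(h^{-1}g)v,v\rangle|^2\,dg\,dh\ll\int_{\Omega_0}|\langle\pi(g)v,v\rangle|^2\,dg.\qedhere\]
\end{proof}

\begin{lemma}\label{degree2}
We have $\fd(\pi,\tau_\pi)\ll\Delta(\pi)$.
\end{lemma}

\begin{proof}
Write $\tau:=\tau_\pi$ and $d_\tau:=\dim\tau$. For $n=2$ we have $\Delta(\pi)\asymp T$, and Lemma~\ref{degree1} applies. For $n\geq3$ we use the spectral localizer of \cite[Th.~7--9, \S7.2--7.3]{BHMM}. It is a continuous function $f$ on $G$, supported in a compact set depending only on $n$, which we may assume to lie in $\Omega_0$. In each irreducible unitary representation $\varpi$, it acts by $h(\varpi)\geq0$ times the projection onto $V_\varpi(\tau)$. Moreover, $h(\pi)\asymp1$, while $h(\varpi)\ll1$ for tempered $\varpi$ containing $\tau$, and
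\[f(1)=\int h(\varpi)\dim V_\varpi(\tau)\,d\varpi\ll\Delta(\pi)\,d_\tau,\]
where $d\varpi$ is the Plancherel measure. By the Plancherel formula, it follows that
\[\|f\|^2=\int h(\varpi)^2\dim V_\varpi(\tau)\,d\varpi\ll\Delta(\pi)\,d_\tau.\]
Let $\varphi(g)$ be the compression of $\pi(g)$ to $V_\pi(\tau)$. Since $\int f\tr\varphi=h(\pi)d_\tau$, the Cauchy--Schwarz inequality gives $\int_{\Omega_0}|\tr\varphi|^2\gg d_\tau/\Delta(\pi)$. As $V_\pi(\tau)$ is irreducible under $K$, Schur orthogonality shows for each unit vector $v$ in it that
\[\int_K\int_K|\langle\varphi(k_1gk_2)v,v\rangle|^2\,dk_1\,dk_2=\frac{\|\varphi(g)\|_{\mathrm{HS}}^2}{d_\tau^2}=\frac1{d_\tau}\int_K|\tr\varphi(kg)|^2\,dk.\]
Integration over the bi-$K$-invariant set $\Omega_0$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm3}}
Let $x\in\Omega$ with $\Phi_\tau(x)\neq0$. Consider the unit vector
\[v:=\|\Phi_\tau(x)\|^{-1}\sum_j\ov{\phi_j(x)}\phi_j\]
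(cf.\ \cite{Sa} and \cite[\S1.4]{BHMM1}). It satisfies $w(x)=\|\Phi_\tau(x)\|\langle w,v\rangle$ for all $w\in V_\pi(\tau)$. Put $c(g):=\langle\pi(g)v,v\rangle$. Fix a left $K$-invariant function $\psi\in C_c^\infty(G)$ with $0\leq\psi\leq1$ and $\psi=1$ on $\Omega_0$. The operator
\[A:=\int_G\psi(g)^4\langle\cdot,\pi(g)v\rangle\pi(g)v\,dg\]
commutes with $K$. Hence $Av\in V_\pi(\tau)$, and evaluation at $x$ gives
\begin{equation}\label{identity}
\int_Gv(xg)\psi(g)^4\ov{c(g)}\,dg=\|\Phi_\tau(x)\|\langle Av,v\rangle=\|\Phi_\tau(x)\|\cdot\|\psi^2c\|^2.
\end{equation}

We claim that $u:=\psi^4c$ is a quasimode. Write $D_i:=\rho(X_i)$. As $D_ic(g)=\langle\pi(g)v,\pi(X_i)v\rangle$, we have $\rho(\cL)c=T^2c$. Integration by parts gives
\[\sum_i\|\psi^3D_ic\|^2=(T^2-1)\|\psi^3c\|^2-6\sum_i\langle\psi^3D_ic,(D_i\psi)\psi^2c\rangle,\]
whence $\|\psi^3D_ic\|\ll T\|\psi^2c\|$. By the Leibniz rule, $\rho(\cL)u-T^2u\ll\psi^2|c|+\sum_i\psi^3|D_ic|$ pointwise. Therefore,
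\[\|u\|+T^{-1}\|\rho(\cL)u-T^2u\|\ll\|\psi^2c\|.\]
By Theorem~\ref{thm4}, with $\Omega$ enlarged to contain the support of $\psi$, the left-hand side of \eqref{identity} is $\ll T^{-\delta}\|\psi^2c\|$. Since $\|\psi^2c\|^2\geq\fd(\pi,\tau)^{-1}$, Theorem~\ref{thm3} follows.

\begin{remark}\label{localremark}
Applying the Cauchy--Schwarz inequality to \eqref{identity}, in place of Theorem~\ref{thm4}, gives the local bound $\|\Phi_\tau(x)\|\ll\fd(\pi,\tau)^{1/2}$.
\end{remark}

\subsection{Proof of Theorems~\ref{thm1} and~\ref{thm2} and Corollary~\ref{cor}}
Theorem~\ref{thm1} follows from Theorem~\ref{thm3}, Lemma~\ref{degree2} and \eqref{DeltaT}. Theorem~\ref{thm2} follows from Theorem~\ref{thm3}, Lemma~\ref{degree1} and \eqref{Tsize}.

Now let $\mu'\in I$, and put $\ell:=\ell_1\dotsm\ell_r$. Weyl's dimension formula and the definition of $\Delta(\pi)$ give
\[\dim\tau_\pi\asymp\ell^s\prod_{i<j\leq r}(1+\ell_i-\ell_j)(\ell_i+\ell_j),\qquad\Delta(\pi)\asymp_I\ell\cdot(\dim\tau_\pi)^2.\]
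Since $\ell_i+\ell_j\geq\sqrt{\ell_i\ell_j}$, we get $\dim\tau_\pi\gg\ell^{s+(r-1)/2}\geq\ell^{(n-2)/4}$. Hence $\Delta(\pi)\ll_I(\dim\tau_\pi)^{2n/(n-2)}$, or equivalently
\[\Delta(\pi)^{1/2}\ll_I(\Delta(\pi)\dim\tau_\pi)^{n/(3n-2)}.\]
For $n=3$ and $r=s=1$ we have $\Delta(\pi)\asymp_I\ell_1^3$. So both parts of Corollary~\ref{cor} follow from Theorem~\ref{thm1}.

\section{A microlocal calculus}\label{sec3}
The remaining sections prove Theorem~\ref{thm4}, so $T$ is now a free large parameter. We need a crude version of the operator calculus of Nelson and Venkatesh \cite{NV}, which was applied to the sup-norm problem for $\GL(2)$ in \cite{AT}. We include the short proof.

Put $B:=T^{1/(20n^2)}$. A \emph{symbol} is a smooth function $a:\fg\to\CC$ that is supported in $\|\xi\|\ll B$ and satisfies $\partial^\alpha a\ll_\alpha B^{|\alpha|}$ for all multi-indices $\alpha$. Estimates involving symbols depend on these implied constants. Write $\xi_X:=\tr(\xi X)$, and normalize the Fourier transform by $a(\xi)=\int_\fg\hat a(X)e^{i\xi_X}\,dX$. Integration by parts gives
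\begin{equation}\label{fourier}
\partial^\alpha\hat a(X)\ll_{\alpha,A}B^{d+|\alpha|}(1+\|X\|/B)^{-A},\qquad A>0.
\end{equation}
Fix an even smooth function $\kappa:\fg\to[0,1]$, supported in $\|X\|\leq1$ and equal to $1$ for $\|X\|\leq1/2$. For $k\in L^1(\fg)$ and $a\in C_c^\infty(\fg)$, put
\[\rho[k]:=\int_\fg k(X)\rho(\exp(X/T))\,dX,\qquad k_a(X):=\kappa(X/B^2)\hat a(X),\qquad\Op(a):=\rho[k_a].\]
The operator norm of $\rho[k]$ is at most $\|k\|_1$. If $a$ is a symbol, then by \eqref{fourier},
\begin{equation}\label{tail}
\|\hat a\|_1\ll B^{2d},\qquad\|k_a-\hat a\|_1+\|\nabla(k_a-\hat a)\|_1\ll T^{-10}.
\end{equation}

\begin{lemma}\label{calculus}
Let $a,b$ be symbols, and let $g\in G$ and $Y\in\fg$ lie in fixed compact sets. Then, with errors measured in operator norm,
\begin{align}
\label{equiv}\rho(g)^{-1}\Op(a)\rho(g)&=\Op(a\circ\Ad g)+O(T^{-1/2}),\\
\label{product}\Op(a)\Op(b)&=\Op(ab)+O(T^{-1/2}),\\
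\label{derivative}T^{-1}\Op(a)\rho(Y)&=\Op(i\xi_Ya)+O(T^{-1/2})\qquad\text{on $C_c^\infty(G)$.}
\end{align}
If $a$ is real-valued, then $\Op(a)$ is self-adjoint of norm $O(1)$.
\end{lemma}

\begin{proof}
As $\Ad g$ preserves the trace form and the Lebesgue measure, \eqref{equiv} is exact when $k_a$ is replaced by $\hat a$ in the definition of $\Op$. So it follows from \eqref{tail}.

Next let $Y\in\fg$ be arbitrary with $\|Y\|\leq B^2$. In the integral for $\Op(a)\rho(\exp(Y/T))$ we substitute $\exp(X/T)\exp(Y/T)=\exp(Z/T)$. By the Baker--Campbell--Hausdorff formula, $Z\ll B^2$ on the support, $X=Z-Y+O(B^2\|Y\|/T)$, and the Jacobian is $1+O(\|Y\|/T)$. Since $k_a$ and $\nabla k_a$ are $O(B^{d+1})$, we obtain
\begin{equation}\label{shift}
\Op(a)\rho(\exp(Y/T))=\rho[k_a(\cdot-Y)]+O(B^{3d+3}\|Y\|/T).
\end{equation}
Integration against $k_b(Y)$ gives $\Op(a)\Op(b)=\rho[k_a*k_b]+O(B^{6d+5}/T)$. Now \eqref{product} follows from \eqref{tail}, the identity $\hat a*\hat b=\widehat{ab}$, and $B^{6d+5}\leq T^{1/2}$. If instead we replace $Y$ by $tY$ in \eqref{shift}, subtract $\Op(a)$, divide by $t$ and let $t\to0$, we find that the left-hand side of \eqref{derivative} is $\rho[-\partial_Yk_a]+O(B^{3d+3}/T)$. This proves \eqref{derivative}, because $-\partial_Y\hat a$ is the Fourier transform of $i\xi_Ya$.

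Finally, let $a$ be real. Then $k_a(-X)=\ov{k_a(X)}$, so $\Op(a)$ is self-adjoint. To bound its norm, we may assume $|a|\leq1$. Then $b:=2-\sqrt{4-a^2}$ is a real symbol with $a^2+b^2=4b$, and \eqref{product} gives
\[\Op(a)^2+(2-\Op(b))^2=4+O(T^{-1/2}).\]
Both operators on the left are positive, whence $\|\Op(a)\|\ll1$.
\end{proof}

\section{The amplified inequality}\label{sec4}
Fix a compact set $\Omega_1\subseteq G$ and a unit vector $\phi\in V_\pi$. For $U\in L^2(G)$ supported in $\Omega_1$, we have
\begin{equation}\label{trivial}
I(U):=\int_GU(g)\ov{\phi(g)}\,dg\ll\|U\|.
\end{equation}
The main result of this section is Lemma~\ref{amplify}. It improves on \eqref{trivial} when the rational matrices that bring $U$ back to itself all fix a certain biquadratic form.

\subsection{Hecke operators}
We view $\Gamma\bs G$ as the space of lattices $\fl=\ZZ^ng$ of row vectors, up to scaling. The Hecke algebra at a prime $p$ is spanned by the operators that sum a function over the sublattices of $\fl$ whose quotient is isomorphic to a given finite $p$-group. Let $\cT_p$ be the sum over the sublattices of index $p$, and let $\lambda_p$ be its eigenvalue on $V_\pi$. Put $\theta:=1/2-1/(n^2+1)$.

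\begin{lemma}\label{spectral}
We have $\lambda_p\ll p^{(n-1)/2+\theta}$. Moreover, there is a Hecke operator $\cD$ at the prime $2$, depending only on $n$, whose eigenvalue on $V_\pi$ has absolute value $\asymp1$, and such that $\cD\cT_p$ has norm $O(p^{(n-1)/2+\theta})$ on all of $L^2(\Gamma\bs G)$.
\end{lemma}

\begin{proof}
By Langlands \cite{La} and M{\oe}glin--Waldspurger \cite{MW}, $L^2(\Gamma\bs G)$ is a direct integral of spaces on which the Hecke operators act by scalars of the following kind. There are unramified unitary cuspidal representations $\sigma_\nu$ of $\GL_{m_\nu}$ and integers $k_\nu\geq1$, with $\sum m_\nu k_\nu=n$, such that at every prime $p$ the Satake parameters $\alpha_1(p),\dotsc,\alpha_n(p)$ are the numbers
\[\alpha\cdot p^{(k_\nu+1)/2-j},\qquad\text{$\alpha$ a Satake parameter of $\sigma_\nu$ at $p$},\quad1\leq j\leq k_\nu.\]
By Luo--Rudnick--Sarnak \cite{LRS}, each $\alpha$ here satisfies $p^{-\theta}\leq|\alpha|\leq p^\theta$. The eigenvalue of $\cT_p$ has absolute value $p^{(n-1)/2}|\sum_j\alpha_j(p)|$. It is therefore $O(p^{(n-1)/2+\theta})$ if all $k_\nu$ equal $1$, and in particular on $V_\pi$.

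Let $\cD$ correspond under the Satake isomorphism to the symmetric Laurent polynomial
\[\prod_{i\neq j}\bigl(2-\alpha_i(2)/\alpha_j(2)\bigr).\]
This is bounded on the spectrum, and it vanishes if some $k_\nu\geq2$. On $V_\pi$, each factor has absolute value at least $2-2^{2\theta}>0$. The lemma follows.
\end{proof}

\subsection{Generic neighbors}
Let $\bv$ be a row and $\bw$ a column of $n$ variables. Let $\cF$ be the group of polynomials in $\ZZ[\bv,\bw]$ of bidegree $(2,2)$, modulo the multiples of $\bv\bw=\sum v_iw_i$. By Gauss's lemma, $\cF$ is free. Its elements have well-defined values at pairs with $\bv\bw=0$. The group $\GL_n(\RR)$ acts on $\cF\otimes\RR$ through $G$ by
\[(gF)(\bv,\bw):=F(\bv g,g^{-1}\bw).\]

Fix a primitive element $F\in\cF$, and write $\fo:=\ZZ^n$. For a lattice $\fz\subseteq\QQ^n$, let $\fz_p:=\fz\otimes\ZZ_p$, and let $\fz_p^\vee$ be the dual lattice of columns. We call $\fz$ \emph{$p$-integral} if
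\[F(\bv,\bw)\in\ZZ_p\qquad\text{whenever}\qquad\bv\in\fz_p,\quad\bw\in\fz_p^\vee,\quad\bv\bw=0.\]
This property depends only on $\fz_p$, and it holds for $\fo$. If $\gamma\in\GL_n(\QQ)$ fixes $F$, then $\fz\gamma$ is $p$-integral if and only if $\fz$ is.

\begin{lemma}\label{neighbors}
For every prime $p\geq13$ there is a set $\cY_p$ of at least $p^{n-1}/2$ sublattices of index $p$ in $\fo$ with the following property. If a $p$-integral lattice $\fz$ contains some $\fy\in\cY_p$, then $\fz_p\supseteq\fo_p$. In particular, $\fy$ is not $p$-integral, and $\fo$ is the only $p$-integral lattice containing $\fy$ with index $p$.
\end{lemma}

\begin{proof}
Call a column $\bw_0\in\FF_p^n$ good if there is a row $\bv_0\in\FF_p^n$ with $\bv_0\bw_0=0$ and $F(\bv_0,\bw_0)\neq0$. The row $\bv':=w_n\bv-(\bv\bw)(0,\dotsc,0,1)$ satisfies $\bv'\bw=0$ identically, and $F(\bv',\bw)$ is congruent to $w_n^2F(\bv,\bw)$ modulo $\bv\bw$. Over $\FF_p$, the polynomial $\bv\bw$ is irreducible, and it does not divide $F$ by primitivity. So $F(\bv',\bw)$ is a nonzero polynomial of degree $6$ over $\FF_p$, and it vanishes on a proportion at most $6/p$ of all pairs $(\bv,\bw)$. Hence at least $p^n/2$ columns are good. They are nonzero, and we let $\cY_p$ consist of the corresponding lattices
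\[\fy=\{\bv\in\fo:\bv\bw_0\equiv0\bmod p\}.\]
Each of these arises from $p-1$ columns.

Suppose that $\fz\supseteq\fy$ but $\fz_p\not\supseteq\fo_p$. Then $\fz_p^\vee$ lies in $\fy_p^\vee=\fo_p^\vee+\ZZ_p\bw_0/p$ but not in $\fo_p^\vee$. So it contains $\bw/p$ for some $\bw\in\ZZ_p^n$ reducing to $\bw_0$. As $\bw$ is primitive, we can lift $\bv_0$ to $\bv\in\ZZ_p^n$ with $\bv\bw=0$. Then $\bv\in\fy_p\subseteq\fz_p$, while $F(\bv,\bw/p)=p^{-2}F(\bv,\bw)\notin\ZZ_p$. Thus $\fz$ is not $p$-integral.
\end{proof}

\subsection{Amplification}
Let $\cG(L)$ be the set of those $g\in\Omega_1\Omega_1^{-1}$ that are positive multiples of integral matrices with entries in $[-L^9,L^9]$. Thus $\#\cG(L)\ll L^{9n^2}$.

\begin{lemma}\label{amplify}
Let $L$ be large, let $\eta>0$, and let $F\in\cF$ be primitive. Let $U$ be supported in $\Omega_1$, with $\|U\|\ll1$. Assume that $|\langle\rho(g)U,U\rangle|\leq\eta$ for all $g\in\cG(L)$ with $gF\neq F$. Then, uniformly in $F$,
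\[|I(U)|^2\ll L^{-1/n^2}+L^{10n^2}\eta.\]
\end{lemma}

\begin{proof}
To a lattice $\fy\subseteq\QQ^n$ we attach the Poincar\'e series
\[[\fy](\fl):=\sum_{\substack{g\in\GL_n(\RR)\\\fy g=\fl}}U(g).\]
By unfolding, $\langle[\fy],\Psi\rangle=\int_GU(g)\ov{\Psi(\fy g)}\,dg$ for $\Psi\in L^2(\Gamma\bs G)$. In particular,
\begin{equation}\label{unfold}
\langle[\fo],\phi\rangle=I(U),\qquad\langle[\fy],[\fz]\rangle=\sum_{\substack{\gamma\in\GL_n(\QQ)\\\fz\gamma=\fy}}\langle\rho(\gamma)U,U\rangle,\qquad\|[\fo]\|\ll1.
\end{equation}
It is immediate from the definition that $\cT_p[\fy]$ is the sum of $[\fz]$ over the lattices $\fz$ containing $\fy$ with index $p$. In the same way, $\cD^*\cD[\fy]$ is a linear combination, with bounded coefficients, of boundedly many $[\fz]$, where $\fz$ contains $\fy$ with index a bounded power of $2$.

Every pair of lattices $\fy,\fz$ that occurs below lies between $m\fo$ and $m^{-1}\fo$ for some integer $m\ll L^2$. If $\gamma$ contributes to \eqref{unfold}, then its image in $G$ lies in $\Omega_1\Omega_1^{-1}$, the matrix $m^2\gamma$ is integral, and $|\det\gamma|\leq m^{2n}$. Hence $m^2\gamma\ll m^4\ll L^8$, so the image of $\gamma$ lies in $\cG(L)$. This image determines $\gamma$, because $\fy$ and $\fz$ determine $|\det\gamma|$. Therefore,
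\begin{equation}\label{gram}
\langle[\fy],[\fz]\rangle=\sum_{\substack{\fz\gamma=\fy\\\gamma F=F}}\langle\rho(\gamma)U,U\rangle+O(L^{9n^2}\eta).
\end{equation}

Let $\cP$ be the set of primes in $[L,2L]$. For $p\in\cP$, put
\[\Psi_p:=\frac1{\#\cY_p}\sum_{\fy\in\cY_p}[\fy],\qquad R_p:=[\fo]-(\cT_p-\lambda_p)\Psi_p.\]
Since $\cT_p$ is normal, we have $\cT_p^*\phi=\ov{\lambda_p}\phi$, and so
\begin{equation}\label{sameI}
\langle R_p,\phi\rangle=I(U).
\end{equation}
We shall show that the functions $\cD R_p$ are not too large and almost orthogonal.

\emph{Diagonal terms.} Suppose that $\gamma F=F$ and $\fy'\gamma=\fy$ with $\fy,\fy'\in\cY_p$. Then $\fo\gamma$ is $p$-integral and contains $\fy$ with index $p$. By Lemma~\ref{neighbors} we have $\fo\gamma=\fo$, that is, $\gamma\in\Gamma$. Only $O(1)$ elements of $\Gamma$ lie in $\Omega_1\Omega_1^{-1}$, and each of them occurs for at most $\#\cY_p$ pairs $(\fy,\fy')$. So \eqref{gram} gives $\|\Psi_p\|^2\ll p^{1-n}+L^{9n^2}\eta$, and Lemma~\ref{spectral} yields
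\begin{equation}\label{diag}
\|\cD R_p\|^2\ll1+p^{n-1+2\theta}\|\Psi_p\|^2\ll L^{2\theta}+L^{10n^2}\eta.
\end{equation}

\emph{Off-diagonal terms.} The term $[\fo]$ cancels in the definition of $R_p$, leaving
\[R_p=\frac1{\#\cY_p}\sum_{\fy\in\cY_p}\Biggl(\lambda_p[\fy]-\sum_{\substack{\fz\supseteq\fy,\ [\fz:\fy]=p\\\fz\neq\fo}}[\fz]\Biggr).\]
The absolute values of the coefficients add up to $O(L^{n-1})$. By Lemma~\ref{neighbors}, none of the lattices in this sum is $p$-integral. On the other hand, if $q\in\cP$ and $q\neq p$, then every lattice in the corresponding expansion of $\cD^*\cD R_q$ agrees with $\fo$ at $p$, so it is $p$-integral. Hence the sum in \eqref{gram} is empty for all relevant pairs, and
\begin{equation}\label{offdiag}
\langle\cD R_p,\cD R_q\rangle=\langle R_p,\cD^*\cD R_q\rangle\ll L^{10n^2}\eta.
\end{equation}

Combining \eqref{sameI}--\eqref{offdiag} with the lower bound for the eigenvalue of $\cD$, we arrive at
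\[|I(U)|^2\ll\Bigl\|\frac1{\#\cP}\sum_{p\in\cP}\cD R_p\Bigr\|^2\ll L^{2\theta-1}\log L+L^{10n^2}\eta.\]
As $1-2\theta>1/n^2$, the proof is complete.
\end{proof}

\section{Diophantine analysis}\label{sec5}
In this section we establish the dichotomy between transverse and parallel matrices. Lemma~\ref{transverse} lowers the dimension in the first case, and Lemma~\ref{parallel} supplies the form $F$ in the second.

\subsection{Flats}
Let $E$ be the Euclidean space of symmetric tensors in $\fg\otimes\fg$, on which $G$ acts by $\Ad\otimes\Ad$. The finite sums of tensors $\xi\otimes\xi$ form the closed, convex, $G$-invariant cone $E^+$ of positive semidefinite tensors. For $x\in G$, let $q_x$ be the linear form on $E$ with
\[q_x(\xi\otimes\xi)=\|x^{-1}\xi x\|^2.\]
We have $q_x(t)\asymp\|t\|$ for $t\in E^+$, locally uniformly in $x$.

A \emph{flat} (relative to $x$) is an affine space $\cA=t+W$ with a chosen base point $t$, where $t\in E^+$, $q_x(t)=1$, and $W$ is a subspace of $\ker q_x$. Let $\Pi$ be the orthogonal projection of $E$ onto $W^\perp$. We put
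\begin{align*}
\cN(\cA,\eps)&:=\{\xi\in\fg:\dist(\xi\otimes\xi,\cA)\leq\eps\},\\
\df(g,\cA)&:=\|\Pi(gt-t)\|+\|\Pi g(1-\Pi)\|_{\mathrm{op}}.
\end{align*}
The defect $\df(g,\cA)$ vanishes if and only if $g\cA=\cA$. In the next two lemmata, $\cA$ is any flat relative to any $x\in\Omega$. Note that $\xi\in\cN(\cA,\eps)$ implies $q_x(\xi\otimes\xi)=1+O(\eps)$, so $\cN(\cA,\eps)$ is uniformly bounded for $\eps\ll1$.

\subsection{Transverse matrices}
\begin{lemma}\label{transverse}
Let $\eps>0$ be small, and let $g\in\Omega_1\Omega_1^{-1}$ satisfy $\df(g,\cA)\geq\eps^{1/2}$. Then the set
\[\{\xi\in\cN(\cA,2\eps):\Ad(g)\xi\in\cN(\cA,2\eps)\}\]
is either empty or contained in $\cN(\cA',\eps^{1/3})$ for a flat $\cA'$ of dimension $\dim\cA-1$.
\end{lemma}

\begin{proof}
Let $A$ be the restriction of $\Pi g$ to $W$. For $\xi$ in the set, write $\xi\otimes\xi=t+w+O(\eps)$ with $w\in W$, so that $w\ll1$. The condition on $\Ad(g)\xi$ gives
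\begin{equation}\label{linear}
\Pi(gt-t)+Aw\ll\eps.
\end{equation}
Suppose that the set contains a point $\xi_1$, with corresponding vector $w_1$. By \eqref{linear} we have $\df(g,\cA)\ll\|A\|+\eps$, hence $\|A\|\gg\eps^{1/2}$. In particular, $W\neq0$. Let $e\in W$ be a unit eigenvector of $A^*A$ for its largest eigenvalue. For every $\xi$ in the set, \eqref{linear} shows that
\[\|A\|\cdot|\langle w-w_1,e\rangle|\leq\|A(w-w_1)\|\ll\eps.\]
Therefore $\xi\otimes\xi$ lies within $O(\eps^{1/2})$ of the flat
\[\cA':=\frac{\xi_1\otimes\xi_1}{q_x(\xi_1\otimes\xi_1)}+(W\cap e^\perp).\qedhere\]
\end{proof}

\subsection{Parallel matrices}
We use the {\L}ojasiewicz inequality in the form \cite[Th.~2.6.6]{BCR}. It says that if $f_1,f_2$ are continuous semialgebraic functions on a locally closed semialgebraic set, and $f_2$ vanishes wherever $f_1$ does, then $f_2^e=hf_1$ for some integer $e\geq1$ and some continuous function $h$.

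\begin{lemma}\label{parallel}
There is an $M=M(n)\geq1$ with the following property. If $L$ is large, then all $g\in\cG(L)$ with $\df(g,\cA)\leq L^{-M}$ fix a common primitive element $F\in\cF$.
\end{lemma}

\begin{proof}
Let $m$ be the rank of $\cF$, and let $S(g)$ be the matrix of $g-1$ in a fixed basis of $\cF$. The polynomial function
\[Q(g_1,\dotsc,g_m):=\det\sum_{i=1}^mS(g_i)^{\mathsf T}S(g_i)\]
on $G^m$ vanishes exactly when the $g_i$ have a common nonzero fixed vector in $\cF\otimes\RR$.

We first show that $Q=0$ whenever $g_1,\dotsc,g_m$ preserve a flat $\cA$ relative to any $x\in G$. The set $\cA\cap E^+$ is nonempty, compact and convex, and the $g_i$ act on it by affine bijections. So they fix its centroid, taken with respect to the Lebesgue measure on its affine hull. This centroid has the form $\sum_j\xi_j\otimes\xi_j$ with $\xi_1\neq0$. The linear map $E\to\cF\otimes\RR$ that sends $\xi\otimes\xi$ to $(\bv\xi\bw)^2$ is $G$-equivariant, so the $g_i$ fix the class of $\sum_j(\bv\xi_j\bw)^2$. This class is nonzero. Indeed, otherwise $\bv\xi_1\bw=0$ for all real $\bv,\bw$ with $\bv\bw=0$. Then every nonzero $\bw$ is an eigenvector of $\xi_1$, so $\xi_1$ is a scalar matrix of trace zero, a contradiction.

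The tuples $(x,t,\Pi,g_1,\dotsc,g_m)$, where $x,g_i\in G$ and $(t,\Pi)$ describes a flat relative to $x$, form a closed semialgebraic set depending only on $n$. By the {\L}ojasiewicz inequality, there is an $e=e(n)$ such that
\begin{equation}\label{loj}
|Q(g_1,\dotsc,g_m)|^e\ll\sum_{i=1}^m\df(g_i,\cA)
\end{equation}
on the compact subset where $x\in\Omega$ and $g_i\in\Omega_1\Omega_1^{-1}$.

Now let $g_1,\dotsc,g_m\in\cG(L)$ have defect at most $L^{-M}$, and let $\gamma_i$ be corresponding integral matrices with entries in $[-L^9,L^9]$. Then $(\det\gamma_i)^2S(g_i)$ is integral. Hence $Q\prod_i(\det\gamma_i)^{4m}\in\ZZ$, so either $Q=0$ or $|Q|\gg L^{-36nm^2}$. With $M:=36enm^2+1$, the bound \eqref{loj} forces $Q=0$. Thus any $m$ of the matrices in the lemma have a common nonzero fixed vector. Since $\cF\otimes\RR$ has dimension $m$, all of them do. Their common fixed space is defined over $\QQ$, so it contains a primitive element of $\cF$.
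\end{proof}

\section{Proof of Theorem~\ref{thm4}}\label{sec6}
We normalize $u$ so that
\begin{equation}\label{normalize}
\|u\|+T^{-1}\|\rho(\cL)u-T^2u\|\leq1,
\end{equation}
and we put $u_x:=\rho(x)u$ and $\Omega_1:=\{\exp X:\|X\|\leq1\}\,\Omega\,\Omega$. Then $u_x$ and all functions $\Op(a)u_x$ are supported in $\Omega_1$, and we have to prove that $I(u_x)\ll T^{-\delta}$. By \eqref{trivial}, we may assume that $T$ is large.

Fix a smooth function $\chi:E\to[0,1]$, equal to $1$ on the unit ball and supported in the ball of radius $2$. For a flat $\cA=t+W$ relative to $x$ and $0<\eps\leq1$, put
\[\beta_{\cA,\eps}(\xi):=\chi\bigl(\Pi(\xi\otimes\xi-t)/\eps\bigr).\]
This function equals $1$ on $\cN(\cA,\eps)$, is supported in $\cN(\cA,2\eps)$, and satisfies $\partial^\alpha\beta_{\cA,\eps}\ll_\alpha\eps^{-|\alpha|}$.

\subsection{Induction on the dimension}
\begin{lemma}\label{induction}
For $0\leq k<\dim E$ there is a constant $c_k=c_k(n)\in(0,1]$ with the following property. Let $B^{-1/2}\leq\eps\leq1$, let $\cA$ be a flat of dimension $k$, and let $a$ be a symbol with values in $[0,1]$, supported in $\cN(\cA,\eps)$. Then
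\[I(\Op(a)u_x)\ll\eps^{c_k}.\]
\end{lemma}

\begin{proof}
We use induction on $k$, with the convention $c_{-1}:=1$. By \eqref{trivial} and Lemma~\ref{calculus}, we may assume that $\eps$ is small. Put
\[\sigma:=\min\Bigl(\frac1{2M},\frac{c_{k-1}}{60n^2}\Bigr),\qquad L:=\eps^{-\sigma}.\]
Let $g_1,\dotsc,g_J$ be the elements of $\cG(L)$ with defect at least $\eps^{1/2}$, so that $J\ll\eps^{-c_{k-1}/6}$. Since $\eps^{1/2}\leq L^{-M}$, Lemma~\ref{parallel} shows that all other elements of $\cG(L)$ fix a common primitive $F\in\cF$.

Write $\beta_j:=\beta_{\cA,\eps}\circ\Ad g_j$, and decompose $a=a_0+a_1+\dotsb+a_J$, where
\[a_0:=a\prod_{i=1}^J(1-\beta_i),\qquad a_j:=a\beta_j\prod_{i<j}(1-\beta_i)\qquad(1\leq j\leq J).\]
The factors $\beta_j$ and $1-\beta_i$ take values in $[0,1]$. By the Leibniz rule, the derivatives of order $\nu$ of any product of at most $J$ of them are $O_\nu((J/\eps)^\nu)$ for $\nu\geq1$. As $J/\eps\ll\eps^{-2}\leq B$, all the $a_j$ are symbols, with uniform constants.

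For $j\geq1$, the symbol $a_j$ is supported in the set of Lemma~\ref{transverse} with $g=g_j$. So it is either zero (as it must be when $k=0$) or supported in $\cN(\cA',\eps^{1/3})$ for a flat $\cA'$ of dimension $k-1$. By the induction hypothesis,
\begin{equation}\label{lower}
\sum_{j=1}^J|I(\Op(a_j)u_x)|\ll J\eps^{c_{k-1}/3}\ll\eps^{c_{k-1}/6}.
\end{equation}

It remains to consider $U:=\Op(a_0)u_x$, which has norm $O(1)$. If $a_0(\Ad(g_j)\xi)\neq0$, then $\beta_j(\xi)=1$ and hence $a_0(\xi)=0$. So $(a_0\circ\Ad g_j)\,a_0=0$, and \eqref{equiv}--\eqref{product} give
\[\langle\rho(g_j)U,U\rangle=\langle\Op(a_0)\rho(g_j)\Op(a_0)u_x,u_x\rangle\ll T^{-1/2}\leq\eps.\]
Thus Lemma~\ref{amplify} applies with $\eta\ll\eps$. Since $L^{10n^2}\leq\eps^{-1/6}$, it yields $|I(U)|^2\ll\eps^{\sigma/n^2}+\eps^{5/6}$. Together with \eqref{lower}, this proves the lemma with $c_k:=\sigma/(2n^2)$.
\end{proof}

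\subsection{Localizing the quasimode}
Let $\cA$ be the whole hyperplane $q_x=1$, which is a flat of dimension $k:=\dim E-1$. Put $\eps:=B^{-1/2}$ and $\beta:=\beta_{\cA,\eps}$. We shall show that
\begin{equation}\label{localized}
\|u_x-\Op(\beta)u_x\|\ll B^{-1}.
\end{equation}

By \eqref{normalize}, $\sum_i\|\rho(X_i)u\|^2\leq\langle\rho(\cL)u,u\rangle\leq2T^2$. Therefore,
\begin{equation}\label{gradient}
\|\rho(X)u_x\|\ll T\|X\|,\qquad\|\rho(\exp(X/T))u_x-u_x\|\ll\|X\|,\qquad X\in\fg.
\end{equation}
The symbol $a(\xi):=\kappa(\xi/B)$ satisfies $\int\hat a=1$ and $\int|\hat a(X)|\,\|X\|\,dX\ll B^{-1}$. Hence \eqref{tail} and \eqref{gradient} give
\begin{equation}\label{highfreq}
\|u_x-\Op(a)u_x\|\ll B^{-1}.
\end{equation}

Put $Y_i:=\Ad(x)X_i$ and $q(\xi):=q_x(\xi\otimes\xi)=\sum_i\xi_{Y_i}^2$. Both $a$ and $\beta$ equal $1$ on $\cN(\cA,\eps)$, so $|q-1|\gg\eps$ on the support of $a-\beta$. There we have $\partial^\alpha(q-1)^{-1}\ll_\alpha\eps^{-1-|\alpha|}$, and consequently
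\[b:=\eps\,\frac{a-\beta}{q-1}\]
is a real symbol. We apply \eqref{derivative} first to $b$ and then to the symbol $B^{-1}\xi_{Y_i}b$. In view of \eqref{gradient}, this gives
\[-T^{-2}\Op(b)\rho(Y_i)^2u_x=\Op(\xi_{Y_i}^2b)u_x+O(BT^{-1/2})\]
in $L^2(G)$. Summing over $i$ and subtracting $\Op(b)u_x$, we obtain
\[\eps\Op(a-\beta)u_x=T^{-2}\Op(b)\rho(x)\bigl(\rho(\cL)-1-T^2\bigr)u+O(BT^{-1/2}).\]
The first term on the right is $O(T^{-1})$ by \eqref{normalize} and Lemma~\ref{calculus}. So $\|\Op(a-\beta)u_x\|\ll B^{3/2}T^{-1/2}\leq B^{-1}$, which together with \eqref{highfreq} proves \eqref{localized}.

Finally, we combine \eqref{localized} with \eqref{trivial}, and we apply Lemma~\ref{induction} to $\beta$ with $2\eps$ in the role of $\eps$. The result is
\[I(u_x)\ll B^{-1}+B^{-c_k/2}\ll T^{-c_k/(40n^2)}.\]
This proves Theorem~\ref{thm4}, and with it Theorems~\ref{thm1}--\ref{thm3} and Corollary~\ref{cor}.

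\begin{thebibliography}{BHMM26}
\bibitem[AT25]{AT} E. Assing and R. Toma, \emph{The orbit method in number theory through the sup-norm problem for $\GL(2)$}, arXiv:2503.06224.
\bibitem[BCR98]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.
\bibitem[BHMM22]{BHMM1} V. Blomer, G. Harcos, P. Maga and D. Mili\'cevi\'c, \emph{Beyond the spherical sup-norm problem}, J. Math. Pures Appl. 168 (2022).
\bibitem[BHMM26]{BHMM} V. Blomer, G. Harcos, P. Maga and D. Mili\'cevi\'c, \emph{The non-spherical sup-norm problem for $\GL(n)$ and generalized spherical functions}, arXiv:2609.19121.
\bibitem[BL03]{BL} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. 233 (2003).
\bibitem[BM16]{BM} V. Blomer and P. Maga, \emph{Subconvexity for sup-norms of cusp forms on $\mathrm{PGL}(n)$}, Selecta Math. 22 (2016).
\bibitem[BR02]{BR} J. Bernstein and A. Reznikov, \emph{Sobolev norms of automorphic functionals}, Int. Math. Res. Not. (2002).
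\bibitem[FS26]{FS} A. de Faveri and Z. Shem-Tov, \emph{Mass equidistribution for lifts on hyperbolic $4$-manifolds}, arXiv:2603.01817.
\bibitem[Gil19]{Gi} N. Gillman, \emph{Explicit subconvexity savings for sup-norms of cusp forms on $\mathrm{PGL}_n(\RR)$}, arXiv:1904.12554.
\bibitem[IS95]{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).
\bibitem[Lan76]{La} R. P. Langlands, \emph{On the functional equations satisfied by Eisenstein series}, Lecture Notes in Math. 544, Springer, 1976.
\bibitem[LRS99]{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. 66, Part 2 (1999).
\bibitem[LV07]{LV} E. Lindenstrauss and A. Venkatesh, \emph{Existence and Weyl's law for spherical cusp forms}, Geom. Funct. Anal. 17 (2007).
\bibitem[Mar14]{Ma} S. Marshall, \emph{Upper bounds for Maass forms on semisimple groups}, arXiv:1405.7033.
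\bibitem[MW89]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).
\bibitem[NV21]{NV} P. D. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).
\bibitem[RW21]{RW} P. Ramacher and S. Wakatsuki, \emph{Subconvex bounds for Hecke--Maass forms on compact arithmetic quotients of semisimple Lie groups}, Math. Z. 298 (2021).
\bibitem[Sar04]{Sa} P. Sarnak, \emph{Letter to Morawetz}, 2004.
\bibitem[SS22]{SS1} Z. Shem-Tov and L. Silberman, \emph{Arithmetic quantum unique ergodicity for products of hyperbolic $2$- and $3$-spaces}, arXiv:2206.05955.
\bibitem[SS24]{SS2} Z. Shem-Tov and L. Silberman, \emph{Homogeneity of arithmetic quantum limits for hyperbolic $4$-manifolds}, arXiv:2402.18218.
\bibitem[SV16]{SV} L. Silberman and A. Venkatesh, \emph{Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras}, arXiv:1606.02267.
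\end{thebibliography}

\end{document}
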